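\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,microtype}
\usepackage{amssymb,mathtools}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Av}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\mean}[1]{[#1]}
\DeclareMathOperator{\dist}{dist}

\title[Large ergodic components in nearly integrable systems]{Ergodic components of almost full measure in nearly integrable Hamiltonian systems with $C^\ell$ perturbations}
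\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H_0$ be a smooth, strictly convex integrable Hamiltonian with $n$ degrees of freedom. By KAM theory, invariant tori fill most of the phase space after every perturbation which is small in $C^\ell$, $\ell>2n$. We prove that the opposite behaviour occurs for every integer $\ell\ge2$ as soon as $n\ge6\ell-2$. There are perturbations, arbitrarily small in $C^\ell$, for which a single ergodic component occupies all but an arbitrarily small part of a given energy surface. Thus the number of derivatives needed to exclude almost ergodic motion grows linearly with $n$, like the number needed for the persistence of a torus. The perturbation is random, and the proof uses no hyperbolicity.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem}
Let $\T=\R/\Z$. We study the system $\dot x=H_y$, $\dot y=-H_x$ on $\T^n\times\R^n$ for
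\begin{equation}\label{eq:H}
  H(x,y)=H_0(y)+h(x,y).
\end{equation}
Throughout, $H_0\in C^\infty(\R^n)$ has a positive definite Hessian and tends to infinity with $\abs y$. The standard example is $H_0=\langle\omega,y\rangle+\frac12\langle y,Cy\rangle$ with $C$ positive definite. We fix an energy $e>\min H_0$. For small $h$ the energy surface $\{H=e\}$ is compact and carries the invariant Liouville measure. For $h=0$ it is a union of invariant tori.

According to the ergodic hypothesis, a small coupling $h$ should destroy the integrals $y_1,\dots,y_n$ so thoroughly that time averages agree with averages over the energy surface. Fermi \cite{Fermi23} argued for a topological version of this claim. KAM theory refutes both for perturbations which are small together with sufficiently many derivatives; see also \cite{MarkusMeyer74}. We ask how many derivatives this refutation really needs. In particular, is there a fixed $\ell$ such that smallness in $C^\ell$ keeps the system far from ergodic for any number of degrees of freedom?

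\subsection{How much smoothness excludes ergodicity?}
For the survival of a single torus the critical number of derivatives is $2n$. A torus with badly approximable frequency persists under $C^{2n}$ perturbations satisfying a Dini condition \cite{Albrecht07,Paulusch26}, and Cheng and Wang \cite{ChengWang13} destroyed any given torus by perturbations small in $C^{2n-\varepsilon}$. For $\ell>2n$ the surviving tori fill most of the phase space. This is due to Bounemoura \cite{Bounemoura20} and Koudjinan \cite{Koudjinan20}, after P\"oschel \cite{Poschel82}. Herman removed all invariant Lagrangian graphs of a twist map at once, in a topology corresponding to $\ell<n+1$; see \cite{Wang14}.

The absence of tori says little about the orbits which replace them. For $C^2$-generic Hamiltonians, topological mixing on typical energy surfaces is known \cite{BFRV17}, in the line of \cite{ABC05}. Generic $C^1$ symplectomorphisms of positive entropy are ergodic \cite{ACW}. These results rest on perturbation lemmas which are tied to that topology. In higher smoothness, Katok \cite{Katok73} constructed ergodic perturbations of completely degenerate integrable systems, to which KAM theory does not apply. Near non-degenerate systems there are perturbations with positive metric entropy \cite{Chen17,BergerTuraev19}, but the chaotic sets obtained there are small. Herman \cite{Herman98} asked for a $C^\infty$ Hamiltonian, $C^\ell$-close to $\frac12\langle y,y\rangle$, with a dense orbit on an energy surface; see \cite{KaloshinSaprykina12} for a result in this direction. Our question concerns most orbits instead of one.

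\subsection{Result}
\begin{mainthm}\label{thm:main}
Let $\ell\ge2$ be an integer, let $n\ge6\ell-2$, and let $H_0$ and $e$ be as above. For every $\varepsilon>0$ there is a compactly supported $h\in C^\ell(\T^n\times\R^n)$ with $\norm h_{C^\ell}<\varepsilon$ such that the energy surface $\{H=e\}$ of \eqref{eq:H} contains an invariant Borel set $\cG$ with the following properties:
\begin{enumerate}
\item The normalized Liouville measure of $\cG$ is greater than $1-\varepsilon$.
\item The flow on $\cG$ is ergodic with respect to the Liouville measure.
\end{enumerate}
\end{mainthm}

In particular, almost all orbits in $\cG$ have the same time averages, and for observables bounded by one these differ from the microcanonical averages by at most $2\varepsilon$. The point of the theorem is that $\ell$ is arbitrary. It is false for $\ell>2n$, so the linear relation between $\ell$ and $n$ has the right order. For $H_0=\frac12\langle y,Cy\rangle$ one perturbation serves all energies in a compact interval of positive numbers (Remark~\ref{rem:homog}).

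We do not obtain ergodicity on the entire surface, and we do not expect the factor $6$ to be optimal. Our perturbation is only of class $C^\ell$; see Remark~\ref{rem:smooth} for what follows in $C^\infty$.

\subsection{Idea of the proof}
Cut a Poincar\'e section into cells of size $v$ and displace each cell by an independent random vector of size about $v^{\ell-1}$. This is a $C^\ell$-small change of the Hamiltonian. Until an orbit enters some cell for the second time, it behaves like a Markov chain, and it diffuses over the energy surface in about $v^{-2(\ell-1)}$ steps. This is the mechanism of stochastic acceleration, analysed by Kesten and Papanicolaou \cite{KP80}. If the system is symmetric in $k>4(\ell-1)$ angles, a random shear of these angles prevents repetitions for that long.

This gives equidistribution only up to a fixed error, since every orbit eventually exhausts the available randomness. To get an ergodic component we build an inexhaustible supply. A shallow potential well turns $2\ell$ degrees of freedom into harmonic oscillators. In the well we place an infinite chain of disjoint flow tubes, which we call towers. They are so long that small perturbations along a tower add up to a thorough shuffle of its cross-section. An orbit can enter a tower only through its base. For this reason the estimates for one tower hold \emph{whatever the dynamics outside it may be}, and the infinitely many scales do not interfere. Most orbits are passed down the whole chain, and this forces invariant functions to be constant on them.

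Accumulating small perturbations along a tower goes back to Pugh \cite{Pugh67}, and Bochi \cite{Bochi10} used random ones. Our shuffle in two rounds, with its collision estimate, resembles the construction of Luby and Rackoff \cite{LubyRackoff88}.

\subsection{Organization}
Random kicks are introduced in Section~\ref{sec:tools}. In Section~\ref{sec:avg} we prove the two estimates for ergodic averages on which everything rests. Section~\ref{sec:proof} combines them to prove Theorem~\ref{thm:main}.

\section{Notation and auxiliary results}\label{sec:tools}

\subsection{Sections and averages}
We write $\abs z$ for the maximum norm of a vector, $\abs A$ for the measure of a set, $\mean\psi_A$ for the mean of $\psi$ over $A$, and $\Ex$ for the expectation. The constants $c,C>0$ depend only on data which have been fixed before. An \emph{automorphism} is an invertible measure preserving map, defined almost everywhere. For an automorphism $g$ put
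\[
  \Av_MF:=\frac1M\sum_{t=0}^{M-1}F\circ g^t .
\]
If $\psi\circ g=\psi$ and $\abs\psi\le1$, then
\begin{equation}\label{eq:dual}
  \Bigl|\int F\psi\Bigr|=\Bigl|\int(\Av_MF)\,\psi\Bigr|\le\norm{\Av_MF}_1 .
\end{equation}

A \emph{section} is a hypersurface in an energy surface which is transverse to the flow. We equip it with its symplectic volume, which is Lebesgue measure in canonical coordinates. Passage maps between sections preserve these measures, and the Liouville measure is locally their product with time.

\subsection{Random kicks}
Let $m$ be even, $0<v\le1$, and let $\Lambda$ be a subgroup of $2v\Z^m$. Let $\Omega$ be a bounded open subset of $\R^m/\Lambda$, with the standard symplectic matrix $J$. A \emph{cell} is a cube $b+(-v,v)^m$, $b\in v\Z^m$, which is contained in $\Omega$. Fix $\kappa\in C_c^\infty((-1,1)^m)$ with $\kappa=1$ on $[-\frac9{10},\frac9{10}]^m$.

To the cells we attach independent random vectors $\xi_b$, uniformly distributed in $[-1,1]^m$, and the time-one maps of the Hamiltonians
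\[
  a\,\kappa\bigl((z-b)/v\bigr)\,\langle J^{-1}\xi_b,z-b\rangle .
\]
For $\abs{z-b}\le\frac9{10}v$ the Hamiltonian vector field equals $a\xi_b$. Cells whose centres are congruent modulo $2v\Z^m$ are disjoint, and their maps together form a \emph{layer}. The composition $f$ of the $2^m$ layers, in a fixed order, is called the \emph{kick} in $\Omega$ with mesh $v$ and amplitude $a$.

\begin{lemma}\label{lem:kick}
If $0<a\le cv$, the following holds.
\begin{enumerate}
\item $f$ is the time-one map of a smooth Hamiltonian $G(t,z)$, compactly supported in $(0,1)\times\Omega$, with $\norm G_{C^\ell}\le Cav^{1-\ell}$.
\item $\abs{f(z)-z}\le v/10$, and $f(z)$ depends only on the $\xi_b$ with $\abs{b-z}<2v$.
\item Let $R$ be an embedded open parallelepiped of diameter at most $C$ whose $2v$-neighbourhood lies in $\Omega$. Then for all $\chi,\psi\in L^2(\Omega)$,
\[
  \int_R\abs{\psi-\mean\psi_R}^2\le Ca^{-2}\,\Ex\norm{\chi\circ f-\psi}_2^2 .
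\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), run the layers one after another. Each layer moves points by at most $Ca$, and its derivative differs from the identity by at most $Ca/v$. For small $c$, compositions of layers therefore move points by at most $v/10$ and have Lipschitz constant at most $2$. This gives (2).

Let $\mathcal E$ be the expectation in (3). Let $f_l$ arise from $f$ when the $\xi_b$ of layer $l$ are replaced by independent copies $\xi_b'$, and put $\Psi_l:=f_l^{-1}\circ f$. Since
\[
  \psi\circ\Psi_l-\psi=(\psi\circ f_l^{-1}-\chi)\circ f+(\chi\circ f-\psi),
\]
we have $\Ex\norm{\psi\circ\Psi_l-\psi}_2^2\le4\mathcal E$. For $z\in R$ choose a cell with $\abs{z-b}\le v/2$. Let $l$ be its layer and $f_-$ the composition of the preceding layers. Then
\[
  \Psi_l(z)=f_-^{-1}\bigl(f_-(z)+a\xi_b-a\xi_b'\bigr).
\]
The density of $\xi_b-\xi_b'$ is at least $4^{-m}$ on $[-1,1]^m$. As $f_-$ preserves volume and is $2$-Lipschitz, $\Psi_l(z)$ has density at least $(4a)^{-m}$ on $\{\abs{z'-z}\le a/2\}$. Summing over $l$ gives
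\[
  a^{-m}\int_R\int_{\abs{z'-z}\le a/2}\abs{\psi(z')-\psi(z)}^2\,dz'\,dz\le C\mathcal E .
\]

Lift $R$ to $\R^m$ and put $I(s):=\int_{R\cap(R-s)}\abs{\psi(z+s)-\psi(z)}^2\,dz$. For $\abs s\le a/4$ compare both $\psi(z)$ and $\psi(z+s)$ with $\psi(z')$, and average over $\abs{z'-z}\le a/4$. This yields $I(s)\le C\mathcal E$. An arbitrary $s\in R-R$ is a sum of at most $C/a$ equal steps of this size, so $I(s)\le Ca^{-2}\mathcal E$ by the convexity of $R$. Now integrate over $R-R$, which has measure $2^m\abs R$, and use $\int I(s)\,ds=2\abs R\int_R\abs{\psi-\mean\psi_R}^2$.
\end{proof}

\subsection{Inserting a kick into a flow}\label{sec:insert}
Suppose that $H=E+K(z)$ in canonical coordinates $(\tau,E,z)$, where $0\le\tau\le1$, $z\in\Omega$, and the flow $S^t$ of $K$ preserves $\Omega$. Let $\beta$ be a cut-off function which equals one near the values taken by $E$ on the energy surface. If $G$ is small, then for
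\begin{equation}\label{eq:insert}
  E+K(z)+\beta(E)\,G(\tau,S^{-\tau}z)
\end{equation}
the energy surface is a graph over $(\tau,z)$ on which $\beta=1$ and $\dot\tau=1$. The passage from $\tau=0$ to $\tau=1$ is then $S^1\circ f$.

Near a relatively compact part of a section with canonical coordinates $z$, the flow box theorem provides such coordinates with $K=0$. After rescaling $\tau$ we can therefore insert a kick into an arbitrarily short and thin flow box. The perturbation has $C^\ell$ norm at most $C\norm G_{C^\ell}$, where $C$ depends on the box.

\subsection{Comparison with a Markov chain}
Let $g$ be a random automorphism of a probability space, which depends on finitely many independent blocks of variables. Assume that $g(z)$ is computed by reading some blocks one after another, the choice of each being determined by $z$ and the values read before. The \emph{associated chain} is $z_{t+1}=g_t(z_t)$, where the $g_t$ are independent copies of $g$ and $z_0$ is distributed according to the invariant measure. It is stationary, and its transition operator $P\chi=\Ex[\chi\circ g]$ is a contraction on every $L^p$.

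\begin{lemma}\label{lem:markov}
The total variation distance between the laws of $(z_t)_{t\le M}$ and $(g^tz_0)_{t\le M}$ is at most the probability that two of the first $M$ steps of the chain read a block with the same label.
\end{lemma}

\begin{proof}
Run the chain, and give each block the value with which its label is first read. Draw the unread blocks independently. This defines a map with the law of $g$, independent of $z_0$, whose orbit agrees with the chain until a label is repeated.
\end{proof}

\section{Two estimates for ergodic averages}\label{sec:avg}

Both estimates concern the composition of a random map with an automorphism $T$. No regularity of $T$ is required, and the constants do not depend on $T$.

\subsection{Systems with a torus symmetry}\label{sec:sym}
Let $k\ge4\ell-3$. Let $\Omega\subset\T^{n-1}\times\R^{n-1}$ be bounded, open, connected, and invariant under the translations $\rho_\theta$, $\theta\in\T^k$, of $k$ of the angles. Fix $0<\eta<1$.

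Let $v$ be a small power of $\frac12$, and put
\[
  a:=v^{\ell-1+1/16},\qquad M:=\lceil v^{-2(\ell-1)-1/4}\rceil .
\]
By Bertrand's postulate there are distinct primes $\nu_1,\dots,\nu_k\in[1/v,2^k/v]$. Multiply the $i$-th of the $k$ angles by $2v\nu_i$ and divide the conjugate action by the same number. This canonical change of coordinates and its inverse are bounded uniformly in $v$.

Let $f$ be the kick in $\Omega$ with mesh $v$ and amplitude $a$ in the new coordinates. Its Hamiltonian has $C^\ell$ norm at most $Cv^{1/16}$. Independently of $f$ and of each other, choose the components $\theta_i$ of $\theta$ uniformly in $\nu_i^{-1}\Z\cap[0,\eta]$. In the new coordinates $\rho_\theta$ is a translation by an element of $2v\Z^{2n-2}$. Hence $\rho_\theta f\rho_\theta^{-1}$ has the same law as $f$.

\begin{proposition}\label{prop:sym}
Let $F$ be bounded, with compact support in $\Omega$ and $\int F=0$. Let $\cX\supseteq\Omega$ be a finite measure space to which $\rho$ extends as a measure preserving action, and let $T$ be an automorphism of $\cX$ commuting with this action. Extend $f$ by the identity and put $g:=\rho_{\pm\theta}\circ T\circ f$, with either sign. Then, for small $v$,
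\[
  \Ex\norm{\Av_MF}_1\le Cv^{1/32},
\]
where $C$ depends only on $\ell$, $\Omega$, $F$, $\eta$ and an upper bound for $\abs\cX$.
\end{proposition}

\begin{proof}
\emph{Repetitions.} For fixed $\theta$ consider the associated chain. By the symmetry just noted, it has the law of $(\rho_{\pm t\theta}z_t^0)$, where $(z_t^0)$ is the chain for $\theta=0$. By Lemma~\ref{lem:kick}(2), steps $s$ and $s+t$ can read a common cell only if both points lie in $\Omega$, at distance at most $4v$.

Fix $(z_t^0)$ and let $\theta$ vary. The condition then confines each $t\theta_i$ to an interval of length $8v$ in the new coordinates. If $\nu_i\nmid t$, different values of $\theta_i$ give values of $t\theta_i$ which are at least $2v$ apart. So the $i$-th condition has probability at most $5/(\eta\nu_i)$. The probability of a repetition is therefore at most
\[
  M\sum_{t=1}^M\prod_{i=1}^k\Bigl(\frac5{\eta\nu_i}+1_{\{\nu_i\mid t\}}\Bigr)\le M^2\prod_{i=1}^k\frac6{\eta\nu_i}\le CM^2v^k\le Cv^{1/2}.
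\]
For the first inequality expand the product, and use that at most $M/\nu$ of the $t$ are divisible by a given product $\nu$ of the primes.

\emph{The chain.} Fix $\theta$. For the chain, the expectation of $\norm{\Av_MF}_2^2$ equals $\langle F,\chi\rangle$, where
\[
  \chi=\sum_{t=0}^{M-1}w_tP^tF,\qquad w_0=\frac1M,\qquad w_t=\frac{2(M-t)}{M^2}\quad(t\ge1).
\]
We have $\norm\chi_2\le\norm F_2$, and summation by parts gives $\norm{\chi-P\chi}_2\le4\norm F_2/M$. Hence
\[
  \Ex\norm{\chi\circ g-\chi}_2^2=2\langle\chi-P\chi,\chi\rangle\le C/M .
\]
Since $\Omega$ is connected, $F$ is a finite sum of bounded functions with integral zero, each supported in a cube which is relatively compact in $\Omega$. Apply Lemma~\ref{lem:kick}(3) on these cubes to the pair $\chi\circ\rho_{\pm\theta}\circ T$, $\chi$. This gives $\langle F,\chi\rangle\le Ca^{-1}M^{-1/2}\le Cv^{1/16}$.

By Lemma~\ref{lem:markov} we obtain $\Ex\norm{\Av_MF}_2^2\le Cv^{1/16}$ for $g$ itself, and the assertion follows.
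\end{proof}

\subsection{Shuffles}\label{sec:shuffle}
Let $d\ge3$, let $u$ be a power of $\frac12$, and let $Z=(-u,u)^{d-1}\times U$, with canonical coordinates $(q,p)$. Here $U$ is an open cube with side between $u$ and $1$. Let $W=\T^{k+1}\times B$, where $B\subset\R^{k+1}$ is a fixed connected finite union of open parallelepipeds. Let $S$ be the time-one map on $W$ of a smooth function of the actions. We let $S$ act on $D:=Z\times W$, and we normalize the measure of $D$. For a large power $M$ of $2$ put
\begin{equation}\label{eq:par}
  N:=M^3,\qquad v:=uN^{-5},\qquad a:=v^{\ell-1}/N,\qquad L:=N^4a^{-2}.
\end{equation}

For $i=1,2$, cut the range of $q_i$ into $N$ equal open intervals. This divides $Z$, and also $D$, into $N$ \emph{slabs of type $i$}. Define
\[
  \Phi_i:=(S\circ f_{i,L})\circ\dots\circ(S\circ f_{i,1}),\qquad\Phi:=\Phi_2\circ\Phi_1,
\]
where the $f_{i,t}$ are independent kicks with mesh $v$ and amplitude $a$ in the union of the slabs of type $i$. Their Hamiltonians have $C^\ell$ norm at most $C/N$. We use two versions:
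\begin{itemize}
\item In a \emph{full shuffle} the kicks are taken in $D$, and $\Pi$ denotes averaging over $D$.
\item In a \emph{partial shuffle} they are taken in $Z$ and act trivially on $W$, and $\Pi$ denotes averaging over $Z$ with the point of $W$ fixed.
\end{itemize}

\begin{proposition}\label{prop:shuffle}
Let $T$ be any automorphism of $D$, and let $g:=T\circ\Phi$. The following holds with $C$ independent of $T$, $u$, $U$ and $M$.
\begin{enumerate}
\item If $\abs F\le1$, and $\Pi F=0$ or $\Pi(F\circ T)=0$, then $\Ex\norm{\Av_MF}_1\le CM^{-1/2}$.
\item If the shuffle is full, $O\subseteq D$ and $m\le M$, then
\[
  \Ex\,\bigl|\{z:\Phi(g^tz)\notin O\text{ for }0\le t<m\}\bigr|\le(1-\abs O)^m+C/M .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Mixing in a slab.} Put $P_i\chi:=\Ex[\chi\circ\Phi_i]$. Let $\Pi_i$ denote averaging over the slabs of type $i$, with the point of $W$ fixed in the partial case. Then $\Pi=\Pi_1\Pi_2$, and the $\Pi_i$ commute with $S$. We claim that
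\begin{equation}\label{eq:slab}
  \norm{P_i\chi-\Pi_i(\chi\circ S^L)}_2\le CN^{-2}\qquad\text{for }\abs\chi\le1 .
\end{equation}

Consider the full case and one slab, with normalized measure. Put $\chi_0:=\chi$ and $\chi_{t+1}:=\Ex[\chi_t\circ S\circ f]$, where $f$ is one kick. Then $\abs{\chi_t}\le1$, $\chi_L=P_i\chi$, and
\[
  \Ex\norm{\chi_t\circ S\circ f-\chi_{t+1}}_2^2=\norm{\chi_t}_2^2-\norm{\chi_{t+1}}_2^2 .
\]
For some $t<L$ the right hand side is at most $1/L$.

Up to a set of relative measure $CvN/u=CN^{-4}$, the slab is covered by a bounded number of parallelepipeds to which Lemma~\ref{lem:kick}(3) applies, one for each piece of $B$. They are linked by overlaps of relative measure at least $c$. Hence the variance of $\chi_{t+1}$ on the slab is at most $Ca^{-2}L^{-1}+CN^{-4}\le CN^{-4}$. All steps preserve the mean and do not increase the variance, which proves \eqref{eq:slab}. In the partial case $S$ commutes with the kicks, and the same argument applies to $\chi\circ S^L$ for each point of $W$.

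The transition operator of the associated chain is $P\chi=P_1P_2(\chi\circ T)$. Thus
\begin{equation}\label{eq:P}
  \norm{P\chi-\Pi(\chi\circ T\circ S^{2L})}_2\le CN^{-2}\qquad\text{for }\abs\chi\le1 .
\end{equation}

\emph{Repetitions.} We regard all variables belonging to one slab as one block. Each step reads two blocks: the slab of type $1$ containing the point, and the slab of type $2$ containing its image under $\Phi_1$.

Let $\sigma$ be the indicator function of a slab, and let $t\ge1$. If the slab has type $1$, the probability that steps $0$ and $t$ both read it is $\langle\sigma,P^t\sigma\rangle$. This is at most $CN^{-2}$ by \eqref{eq:P}, since $\Pi\sigma=1/N$ and $\int P^{t-1}\sigma=1/N$. If it has type $2$, the probability is $\langle\sigma,P_2((P^{t-1}P_1\sigma)\circ T)\rangle$. This is also at most $CN^{-2}$, because $\norm{P_1\sigma-1/N}_2\le CN^{-2}$ by \eqref{eq:slab}. Summing over slabs and pairs of steps, we see that the error in Lemma~\ref{lem:markov} is at most $CM^2/N=C/M$.

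\emph{Conclusion.} Under either hypothesis of (1), \eqref{eq:P} gives $\abs{\langle F,P^tF\rangle}\le CN^{-2}$ for all $t\ge1$. Hence $\Ex\norm{\Av_MF}_2^2\le C/M$. For (2), let $\sigma$ be the indicator function of $D\setminus T(O)$. For the chain, the probability in question is $\int P(\sigma P(\sigma\cdots P\sigma))$, with $m$ factors $\sigma$. By \eqref{eq:P} it differs from $(1-\abs O)^m$ by at most $CmN^{-2}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Put $d:=2\ell$ and $k:=n-d-1\ge4\ell-3$. We split $x=(x',x'')$ and $y=(y',y'')$ into the first $d$ and the last $k+1$ components, and we write $x''=(\hat x,x_n)$. Let $\omega:=\nabla H_0$ and $\Sigma:=\{H_0=e\}\subset\R^n$.

\subsection{The well}
The Gauss map of $\Sigma$ is a diffeomorphism onto the unit sphere. Let $y^0\in\Sigma$ be a point at which $\omega$ is parallel to the basis vector $e_{n-1}$. By the Morse lemma with parameters there are coordinates $(Y,y'')$ near $y^0$ in which
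\[
  H_0=K(y'')+\tfrac12\langle Y,Y\rangle .
\]
On $\{Y=0\}$ we have $\omega=(0,\nabla K)$. For $\abs{x'}<\frac12$ the conjugate coordinates are
\[
  X=(\partial y'/\partial Y)^Tx',\qquad\tilde x=x''+(\partial y'/\partial y'')^Tx' .
\]

Take a short arc around $e_{n-1}$ on the great circle through $e_{n-1}$ and $e_n$. Its preimage under the Gauss map is an arc $\gamma\subset\Sigma\cap\{Y=0\}$, whose end points $y^\pm$ satisfy $\pm\omega_n(y^\pm)>0$. We make the following choices in turn.
\begin{itemize}
\item Compact sets $\Sigma^\pm\subset\Sigma\cap\{\pm\omega_n>0\}$, disjoint from $\gamma$, such that $\T^n\times(\Sigma^+\cup\Sigma^-)$ has normalized Liouville measure greater than $1-\varepsilon/2$.
\item A number $\delta>0$ such that $\pm\omega_n>4\delta$ on $\Sigma^\pm\cup\{y^\pm\}$, and such that the sets $\Sigma\cap\{\pm\omega_n\ge2\delta\}$ are discs bounded by regular level sets of $\omega_n|_\Sigma$.
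\item A neighbourhood $V=\{\abs Y<\delta',\ y''\in V''\}$ of $\gamma$ whose closure does not meet $\Sigma^\pm$, and on whose closure $\omega_n$ varies by less than $\delta$ for fixed $y''$.
\item A small number $0<\eta<\delta/4$, which will be specified at the end in terms of these data.
\end{itemize}

Let $\alpha\in(0,\infty)^d$ be badly approximable, in the sense that
\begin{equation}\label{eq:bad}
  \max_{i<d}\dist(t\alpha_i/\alpha_d,\Z)\ge c\,t^{-1/(d-1)}\qquad\text{for all integers }t\ge1 .
\end{equation}
Such vectors exist \cite[Chapter~II]{Schmidt80}, and the condition is invariant under scaling. Let $\kappa_1(x',y)$ be a cut-off function, supported in $\{\abs{x'}<\frac14\}\times V$ and equal to one near $\{0\}\times\gamma$. Put
\[
  H_1:=H_0+\kappa_1\sum_{i=1}^d2\pi^2\alpha_i^2X_i^2 .
\]
We take $\alpha$ so small that $\norm{H_1-H_0}_{C^\ell}<\eta$ and that the sections
\[
  \Gamma^\pm:=\{H_1=e,\ x_n=0,\ \pm\omega_n>2\delta\}
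\]
are connected, as they are for $H_0$. By convexity in $y_n$, the canonical coordinates $(x_i,y_i)_{i<n}$ embed each of them into $\T^{n-1}\times\R^{n-1}$. They contain the compact sets $A_0^\pm:=\{x_n=0,\ y\in\Sigma^\pm\}$.

Where $\kappa_1=1$, the variables $(X,Y)$ describe $d$ harmonic oscillators. In their action-angle variables $(\phi,I)$, with $\phi\in\T^d$, we have $H_1=\langle\alpha,I\rangle+K(y'')$. Fix a small $I^*\in(0,\infty)^d$, put $E^*:=\langle\alpha,I^*\rangle$, and introduce local canonical coordinates by
\[
  \phi=\tau\alpha+(q,0),\qquad E=\langle\alpha,I\rangle,\qquad p_i=I_i-I_i^*\quad(i<d).
\]
Then $H_1=E+K(y'')$. By \eqref{eq:bad}, for small $u$,
\begin{equation}\label{eq:inj}
  (\tau,q)\mapsto\phi\quad\text{is injective on }\{\abs q<u,\ \abs\tau<c\,u^{1-d}\}.
\end{equation}

Since $\nabla K\ne0$, the projection of $\gamma$ to the $y''$-space can be moved slightly so that it lies in $\{K=e-E^*\}$. Choose $r>0$, thin open neighbourhoods $B\Subset B'$ of the new arc, and open cubes $B^\pm\subset B$ around its end points, such that:
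\begin{itemize}
\item $B$ is a connected finite union of open cubes;
\item the above coordinates and the formula for $H_1$ are valid for $\abs p\le r$, $\abs{E-E^*}\le r$, $y''\in\overline{B'}$;
\item in this region $\pm\omega_n>2\delta$ whenever $y''\in\overline{B^\pm}$;
\item $\abs{e-K-E^*}<r/2$ on $\overline{B'}$.
\end{itemize}

Finally we allow a change of the period lattice. For $\theta\in[0,\eta]^k$ we replace the period $e_n$ of $x$ by $e_n-(0,\theta,0)$ and keep the other periods. Functions which do not depend on $x''$, such as $H_1$, are defined for every $\theta$. A linear canonical map, $C\eta$-close to the identity, restores the standard lattice. The vector $\theta$ will be chosen at random in Section~\ref{sec:connect}, and all constants are uniform in $\theta$.

\subsection{The towers}
Let $j_0$ be large. For $j\ge j_0$ put
\[
  u_j:=2^{-j^4},\qquad M_j:=2^{\lceil j^{7/2}\rceil},\qquad U_j:=(2^{-j-1},2^{-j+1})^{d-1},\qquad Z_j:=(-u_j,u_j)^{d-1}\times U_j .
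\]
Define $N_j$ and $L_j$ by \eqref{eq:par}, and put $t_{j_0}:=0$, $t_{j+1}:=t_j+2L_j$. The $j$-th \emph{tower} is the set
\[
  \{t_j<\tau<t_{j+1},\ (q,p)\in Z_j,\ \abs{E-E^*}<r,\ y''\in B'\}.
\]
We have $M_j=u_j^{-o(1)}$ and $u_{j+1}=u_j^{1+o(1)}$, hence $t_{j+2}\le u_j^{-2(\ell-1)-o(1)}$. Since $d-1>2(\ell-1)$, \eqref{eq:inj} shows that each tower is embedded and that consecutive towers are disjoint. All other pairs are disjoint because $U_i\cap U_j=\emptyset$ for $\abs{i-j}\ge2$.

Let $W$ be the set of all $(\tilde x,y'')$ with $y''\in B$. After the lattice has been restored, it has the form required in Section~\ref{sec:shuffle}. The \emph{base} $D_j$ and the \emph{top} of the tower are the copies of $Z_j\times W$ in the energy surface at $\tau=t_j$ and at $\tau=t_{j+1}$. Let $O_j$ be the intersection of the top with $D_{j+1}$. It is a copy of $(Z_j\cap Z_{j+1})\times W$, and
\begin{equation}\label{eq:ratio}
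  \abs{D_j}\le2^{Cj^3}\abs{O_j},\qquad\abs{D_{j+1}}\le C\abs{O_j}.
\end{equation}
We also put $O_{j_0-1}:=D_{j_0}\cap\{p_1>2^{-j_0}\}$. The parts of $D_j$ and $O_j$ on which $y''\in B^\pm$ are denoted by $D_j^\pm$ and $O_j^\pm$.

Let $j_1>j_0$ be a second index, to be chosen below. Using \eqref{eq:insert} on each unit interval of $\tau$, we insert independent shuffles with parameters $u_j$, $M_j$ into the towers: partial ones for $j<j_1$ and full ones for $j\ge j_1$. The map $S$ is the time-one map of $K$. For a partial shuffle we also multiply the perturbation by a fixed function of $y''$ which is supported in $B'$ and equals one near $\overline B$. This perturbation does not depend on $x''$.

The perturbation in tower $j$ has $C^\ell$ norm at most $C/N_j$. For large $j_0$ the sum therefore converges in $C^\ell$ and has norm less than $\eta$. We also take $j_0$ so large that
\begin{equation}\label{eq:sum}
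  \sum_{j\ge j_0}\bigl(2^{Cj^3}M_j^{-1/2}+C\,2^{j^2}e^{-j^3}\bigr)<\eta
\end{equation}
for the constants $C$ which occur in Sections~\ref{sec:comp} and \ref{sec:measure}. They do not depend on $j_0$ or on later choices.

\subsection{Connecting the towers with the energy surface}\label{sec:connect}
Define
\begin{align*}
  \cC&:=\{\abs p\le2^{1-j_0},\ \abs{E-E^*}\le r,\ y''\in\overline{B'}\},\\
  \cN^\pm&:=\{-3/\delta<\tau<0,\ \abs q<u_{j_0},\ p_1>2^{-j_0},\ \abs p<r/2,\ \abs{E-E^*}<r,\ y''\in B^\pm\}.
\end{align*}
By \eqref{eq:inj}, the compact set $\cP:=\cC\setminus(\cN^+\cup\cN^-)$ contains all towers and their bases. No further perturbation will be made on $\cP$.

For large $j_0$, the sets $A_0^\pm$ and $\Gamma^\pm\cap\cN^\pm$ lie in one component of $\Gamma^\pm\setminus\cP$. Indeed, the set $\{p=0,\ y''\in\overline{B'}\}$ has codimension $d-1\ge3$ and does not disconnect $\Gamma^\pm$. So its complement contains a compact connected set which contains both $A_0^\pm$ and $\Gamma^\pm\cap\{\abs p=r/2,\ y''\in\overline{B^\pm}\}$. For large $j_0$ this set misses $\cC$. It can be reached from any point of $\Gamma^\pm\cap\cN^\pm$ by increasing $p$ radially. We now fix $j_0$.

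Follow the orbits of $H_1$ backwards from $O_{j_0-1}^\pm$ to their last crossing of $x_n=0$. This takes time at most $2/\delta$. Up to a null set, the crossing points form a subset of $\Gamma^\pm\cap\cN^\pm$ which does not depend on $\theta$. Let $A_1^\pm$ be a compact part of this subset of relative measure greater than $1-\eta$.

Choose a connected open set $\Omega^\pm\Subset\Gamma^\pm\setminus\cP$ which contains $A_0^\pm\cup A_1^\pm$ and is invariant under translations of $\hat x$. Choose disjoint flow boxes starting at $\Omega^\pm$, so short and thin that their closures miss $\cP$. Put
\[
  F^\pm:=\frac{1_{A_0^\pm}}{\abs{A_0^\pm}}-\frac{1_{A_1^\pm}}{\abs{A_1^\pm}} .
\]
For a small mesh $v$, take the number $M$, the random vector $\theta$ and kicks $f^\pm$ in $\Omega^\pm$ as in Section~\ref{sec:sym}, independently of the variables of the towers. Insert the kicks into the flow boxes. Let $H$ be the resulting random Hamiltonian, consisting of $H_1$, all shuffles and these two kicks.

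To apply Proposition~\ref{prop:sym}, consider first $H_1$ with the partial shuffles only. This Hamiltonian does not depend on $x''$, it equals $H_0$ for $y\notin V$, and it is $2\eta$-close to $H_0$. Along its orbits $\omega_n$ therefore varies by less than $\delta$, and the orbits through $\Omega^\pm$ satisfy $\pm\dot x_n>\delta/2$ for all times.

Let $\cX^\pm$ be the set of all crossings of $x_n=0$ by these orbits. Its measure is bounded by a constant. The return map on $\cX^\pm$ is $\rho_{\pm\theta}\circ T$, where $T$ is the return map for the standard lattice, and $T$ commutes with the translations of $\hat x$. After the kicks are inserted, the return map is $g^\pm=\rho_{\pm\theta}\circ T\circ f^\pm$. By Proposition~\ref{prop:sym} we can fix $v$, independently of $j_1$, such that the kicks contribute less than $\eta$ to the $C^\ell$ norm and
\begin{equation}\label{eq:bulk}
  \Ex\norm{\Av_MF^\pm}_1<\eta\qquad\text{for the map }g^\pm .
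\end{equation}
The set $(f^\pm)^{-1}A_1^\pm$ lies in the $Cv$-neighbourhood of the compact set $A_1^\pm$ and has the same measure. So we may also assume that the symmetric difference of these two sets has measure less than $\eta\abs{A_1^\pm}$. Finally we fix $j_1$ with
\begin{equation}\label{eq:j1}
  M\,\norm{F^\pm}_\infty\sum_{j\ge j_1}\abs{D_j}<\eta .
\end{equation}

\begin{lemma}\label{lem:bulk}
Let $\psi$ be the indicator function of a Borel subset of $\{H=e\}$ which is invariant under the flow of $H$. Then
\[
  \bigl|\mean\psi_{A_0^\pm}-\mean\psi_{O_{j_0-1}^\pm}\bigr|\le\norm{\Av_MF^\pm}_1+3\eta .
\]
\end{lemma}

\begin{proof}
We omit the sign, and we put $\psi=0$ off the energy surface. An orbit of $H$ starting in $\Omega$ is described by $g$ until it reaches a base $D_j$ with $j\ge j_1$. The initial points for which this happens before the $M$-th return form a set of measure at most $M\sum_{j\ge j_1}\abs{D_j}$. By \eqref{eq:j1}, $\int F\psi$ therefore differs from $\int F\cdot\psi\circ g^t$ by at most $\eta$ for $t<M$. Averaging over $t$ gives
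\[
  \abs{\mean\psi_{A_0}-\mean\psi_{A_1}}\le\norm{\Av_MF}_1+\eta .
\]
Replacing $A_1$ by $f^{-1}A_1$ changes the mean by at most $\eta$. The flow of $H$ carries $f^{-1}A_1$ onto a subset of $O_{j_0-1}$ of relative measure greater than $1-\eta$, which accounts for the third $\eta$.
\end{proof}

\subsection{The ergodic component}\label{sec:comp}
We record two properties of the flow of $H$ on the energy surface.
\begin{enumerate}
\item[(a)] An orbit which meets some base enters towers only through their bases.
\item[(b)] An orbit starting in $D_j$ meets no tower with index greater than $j$ before it reaches $D_{j+1}$.
\end{enumerate}
For (a), note that orbits do not cross the sides of a tower, and that the part of $\cC$ with $y''\notin B$ is invariant. For (b), note that on $\cP$ the variable $p$ changes only inside the towers, and that tower $i$ keeps it in $U_i$. Hence the part of $\cC$ with $p\in\bigcup_{i\ge j+2}U_i$, which lies in $\cP$, can be entered only in tower $j+1$.

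By (a) and Poincar\'e recurrence, the first return map of $D_j$ is $T_j\circ\Phi^{(j)}$. Here $\Phi^{(j)}$ is the shuffle of tower $j$, and $T_j$ is the passage from its top back to its base. The automorphism $T_j$ does not depend on the variables of tower $j$. We may therefore apply Proposition~\ref{prop:shuffle} conditionally on all other variables, with test functions which depend on those. From now on the measure of each base is normalized.

\begin{lemma}\label{lem:atom}
There is a random Borel set $\Xi\subseteq D_{j_1}$ with
\[
  \Ex\abs{D_{j_1}\setminus\Xi}\le\sum_{j\ge j_1}2^{j^2}\bigl(e^{-j^3}+C/M_j\bigr)
\]
such that, almost surely, every bounded invariant Borel function is constant almost everywhere on $\Xi$.
\end{lemma}

\begin{proof}
\emph{Passing down the chain.} Let $j\ge j_1$, let $b_j$ be the relative measure of $O_j$ in the top of tower $j$, and put $m_j:=\lceil j^3/b_j\rceil$. Then $m_j\le M_j$ by \eqref{eq:ratio}. Let $D_j'\subseteq D_j$ be the set of points which reach $D_{j+1}$ after at most $m_j$ passages through tower $j$. Proposition~\ref{prop:shuffle}(2) gives
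\begin{equation}\label{eq:loss}
  \Ex\abs{D_j\setminus D_j'}\le e^{-j^3}+C/M_j .
\end{equation}

Let $\pi_j\colon D_j'\to D_{j+1}$ be the first entrance map. On the set of points which need a given number of passages, $\pi_j$ is injective and preserves symplectic volume. By \eqref{eq:ratio}, the image of the normalized measure under $\pi_j$ therefore has density at most $Cm_jb_j\le Cj^3$.

Let $\Xi_j\subseteq D_{j_1}$ be the domain of $\sigma_j:=\pi_{j-1}\circ\dots\circ\pi_{j_1}$, where $\sigma_{j_1}$ is the identity. Put $\Xi:=\bigcap_j\Xi_j$. The image of the measure on $\Xi_j$ under $\sigma_j$ has density at most $\prod_{j_1\le i<j}Ci^3\le2^{j^2}$. Hence $\abs{\Xi_j\setminus\Xi_{j+1}}\le2^{j^2}\abs{D_j\setminus D_j'}$, and \eqref{eq:loss} gives the stated estimate.

\emph{Invariant functions.} Let $A\subseteq D_{j_1}$ belong to a countable algebra which generates the Borel sets. Let $F_j$ be the density of the image under $\sigma_j$ of the measure on $A\cap\Xi_j$. Then $0\le F_j\le2^{j^2}$ and $\int F_j=\abs{A\cap\Xi_j}$. By (b), $F_j$ does not depend on the variables of tower $j$. For every invariant $\psi$ with $\abs\psi\le1$, \eqref{eq:dual} gives
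\[
  \Bigl|\int_{A\cap\Xi_j}\psi-\abs{A\cap\Xi_j}\,\mean\psi_{D_j}\Bigr|
  =\Bigl|\int_{D_j}\bigl(F_j-\mean{F_j}_{D_j}\bigr)\psi\Bigr|
  \le\bigl\|\Av_{M_j}\bigl(F_j-\mean{F_j}_{D_j}\bigr)\bigr\|_1 .
\]
The right hand side does not involve $\psi$. By Proposition~\ref{prop:shuffle}(1) its expectation is at most $C2^{j^2}M_j^{-1/2}$, which is summable. So almost surely it tends to zero for all $A$ in the algebra.

Given $\psi$, let $\lambda$ be a limit point of the sequence $\mean\psi_{D_j}$. Then $\int_{A\cap\Xi}(\psi-\lambda)=0$ for all these $A$. Hence $\psi=\lambda$ almost everywhere on $\Xi$.
\end{proof}

Let $\cG$ be the union of the orbits through $\Xi$. It is an invariant Borel set. The orbits through a null subset of a section form a null set. So Lemma~\ref{lem:atom} shows that, almost surely, every invariant Borel subset of $\cG$ is null or has null complement in $\cG$.

\subsection{The measure of the component}\label{sec:measure}
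Let $\psi:=1_\cG$. We carry the information that $\psi=1$ on $\Xi$ back through the partial shuffles.

For $j_0\le j\le j_1$, the difference of the normalized indicator functions of $O_{j-1}^\pm$ and $D_j^\pm$ is annihilated by $\Pi$. For $j_0\le j<j_1$ the same holds on the top of tower $j$, for $O_j^\pm$ and the part of the top with $y''\in B^\pm$. We transfer this second function to the base by $T_j$. Since a partial shuffle preserves $y''$, the mean of $\psi$ over that part of the top equals $\mean\psi_{D_j^\pm}$.

By \eqref{eq:ratio} all these functions are bounded by $2^{Cj^3}$. So \eqref{eq:dual} and Proposition~\ref{prop:shuffle}(1) bound the difference of the means of $\psi$ over any two consecutive sets in the sequence
\[
  O_{j_0-1}^\pm,\ D_{j_0}^\pm,\ O_{j_0}^\pm,\ D_{j_0+1}^\pm,\ \dots,\ O_{j_1-1}^\pm,\ D_{j_1}^\pm .
\]
For the pairs containing $D_j^\pm$, the bound has expectation at most $2^{Cj^3}M_j^{-1/2}$. Moreover, $1-\mean\psi_{D_{j_1}^\pm}\le C\abs{D_{j_1}\setminus\Xi}$. Lemma~\ref{lem:atom} and \eqref{eq:sum} now give $\Ex(1-\mean\psi_{O_{j_0-1}^\pm})\le\eta$. With Lemma~\ref{lem:bulk} and \eqref{eq:bulk} we obtain
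\[
  \Ex\bigl(1-\mean\psi_{A_0^\pm}\bigr)\le5\eta .
\]
Fix a realization for which the conclusion of Lemma~\ref{lem:atom} holds and $\mean\psi_{A_0^\pm}\ge1-10\eta$ for both signs.

Let $t(z)$ be the time from $z\in A_0^\pm$ to the next crossing of $x_n=0$. The Liouville measure of $\cG$, before normalization, is at least
\[
  \int_{A_0^+}\psi\,t+\int_{A_0^-}\psi\,t .
\]
For $H_0$ and $\psi=1$ this expression is the measure of $\T^n\times(\Sigma^+\cup\Sigma^-)$. We have $\norm{H-H_0}_{C^\ell}\le3\eta$. So, as $\eta\to0$, the function $t$ and the total measure of the energy surface converge to their unperturbed values, uniformly in all later choices. For small $\eta$ the normalized measure of $\cG$ is therefore greater than $1-\varepsilon$.

It remains to restore the standard lattice. On a fixed compact neighbourhood of $\T^n\times\Sigma$, the transformed Hamiltonian differs from $H_0$ by at most $C\eta$ in $C^\ell$, where $C$ depends only on $H_0$, $e$ and $\ell$. We cut off this difference outside a fixed smaller neighbourhood and call the result $h$. For small $\eta$ the cut-off does not affect the energy surface, and $\norm h_{C^\ell}<\varepsilon$. This proves Theorem~\ref{thm:main}.\qed

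\begin{remark}\label{rem:homog}
Translate $y$ so that $\Sigma$ surrounds the origin. Replace $H_0$ and $H$ by the functions which are positively homogeneous of degree two in $y$ and equal to one on the respective energy surfaces. They are $C^\ell$-close on compact subsets of $\{y\ne0\}$, and the first is smooth with positive definite Hessian there. On the perturbed surface this only changes time, by a factor close to its value for $h=0$, and all positive energy levels carry the same dynamics up to scaling.

For $H_0=\frac12\langle y,Cy\rangle$ we thus obtain Finsler metrics on $\T^n$, not necessarily reversible and $C^\ell$-close to a flat metric, whose geodesic flow has an ergodic component of almost full measure on every energy level. The same reduction, combined with \cite{Bounemoura20}, shows that Theorem~\ref{thm:main} fails for $\ell>2n$.
\end{remark}

\begin{remark}\label{rem:smooth}
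Let finitely many continuous observables, bounded by one, be given. For the Hamiltonian of Theorem~\ref{thm:main}, their averages over some finite time differ from the microcanonical averages by less than $3\sqrt\varepsilon$ in $L^2$. This inequality survives $C^2$-small changes of $H$, and by the mean ergodic theorem it implies the same inequality for the averages over infinite time. So this approximate form of the ergodic hypothesis holds on a non-empty open set of $C^\ell$-small perturbations, which contains perturbations of class $C^\infty$.
\end{remark}

\begin{thebibliography}{99}\small
\bibitem{Albrecht07} J. Albrecht, On the existence of invariant tori in nearly-integrable Hamiltonian systems with finitely differentiable perturbations, \emph{Regul. Chaotic Dyn.} \textbf{12} (2007), 281--320.
\bibitem{ABC05} M.-C. Arnaud, C. Bonatti, S. Crovisier, Dynamiques symplectiques g\'en\'eriques, \emph{Ergodic Theory Dynam. Systems} \textbf{25} (2005), 1401--1436.
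\bibitem{ACW} A. Avila, S. Crovisier, A. Wilkinson, Symplectomorphisms with positive metric entropy, arXiv:1904.01045.
\bibitem{BergerTuraev19} P. Berger, D. Turaev, On Herman's positive entropy conjecture, \emph{Adv. Math.} \textbf{349} (2019), 1234--1288.
\bibitem{BFRV17} M. Bessa, C. Ferreira, J. Rocha, P. Varandas, Generic Hamiltonian dynamics, arXiv:1203.3849.
\bibitem{Bochi10} J. Bochi, $C^1$-generic symplectic diffeomorphisms: partial hyperbolicity and zero centre Lyapunov exponents, \emph{J. Inst. Math. Jussieu} \textbf{9} (2010), 49--93.
\bibitem{Bounemoura20} A. Bounemoura, Positive measure of KAM tori for finitely differentiable Hamiltonians, \emph{J. \'Ec. polytech. Math.} \textbf{7} (2020), 1113--1132.
\bibitem{Chen17} D. Chen, Positive metric entropy in nondegenerate nearly integrable systems, \emph{J. Mod. Dyn.} \textbf{11} (2017), 43--56.
\bibitem{ChengWang13} C.-Q. Cheng, L. Wang, Destruction of Lagrangian torus for positive definite Hamiltonian systems, \emph{Geom. Funct. Anal.} \textbf{23} (2013), 848--866.
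\bibitem{Fermi23} E. Fermi, Beweis, dass ein mechanisches Normalsystem im allgemeinen quasi-ergodisch ist, \emph{Phys. Z.} \textbf{24} (1923), 261--265.
\bibitem{Herman98} M.\,R. Herman, Some open problems in dynamical systems, \emph{Doc. Math.}, Extra Vol. ICM 1998, II, 797--808.
\bibitem{KaloshinSaprykina12} V. Kaloshin, M. Saprykina, An example of a nearly integrable Hamiltonian system with a trajectory dense in a set of maximal Hausdorff dimension, \emph{Comm. Math. Phys.} \textbf{315} (2012), 643--697.
\bibitem{Katok73} A.\,B. Katok, Ergodic perturbations of degenerate integrable Hamiltonian systems, \emph{Math. USSR-Izv.} \textbf{7} (1973), 535--571.
\bibitem{KP80} H. Kesten, G.\,C. Papanicolaou, A limit theorem for stochastic acceleration, \emph{Comm. Math. Phys.} \textbf{78} (1980), 19--63.
\bibitem{Koudjinan20} C.\,E. Koudjinan, A KAM theorem for finitely differentiable Hamiltonian systems, \emph{J. Differential Equations} \textbf{269} (2020), 4720--4750.
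\bibitem{LubyRackoff88} M. Luby, C. Rackoff, How to construct pseudorandom permutations from pseudorandom functions, \emph{SIAM J. Comput.} \textbf{17} (1988), 373--386.
\bibitem{MarkusMeyer74} L. Markus, K.\,R. Meyer, Generic Hamiltonian dynamical systems are neither integrable nor ergodic, \emph{Mem. Amer. Math. Soc.} \textbf{144} (1974).
\bibitem{Paulusch26} J. Paulusch, Differentiable invariant tori in nearly integrable Hamiltonian systems with $C^{2n}$ perturbations satisfying a Dini condition, preprint, 2026, arXiv:2611.37156.
\bibitem{Poschel82} J. P\"oschel, Integrability of Hamiltonian systems on Cantor sets, \emph{Comm. Pure Appl. Math.} \textbf{35} (1982), 653--696.
\bibitem{Pugh67} C.\,C. Pugh, The closing lemma, \emph{Amer. J. Math.} \textbf{89} (1967), 956--1009.
\bibitem{Schmidt80} W.\,M. Schmidt, \emph{Diophantine approximation}, Lecture Notes in Math. \textbf{785}, Springer, Berlin, 1980.
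\bibitem{Wang14} L. Wang, Total destruction of Lagrangian tori, arXiv:1403.0987.
\end{thebibliography}
\end{document}
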